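\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IW}{\mathbb{W}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\Hh}{\mathrm{H}}
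\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ran}{r_{\mathrm{an}}}

\title{\textbf{\large Algebraicity of Tate Classes in Families of Surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Tate conjecture for divisors for surfaces in characteristic $p$ of arbitrarily large geometric genus, provided that they have enough moduli. For elliptic surfaces over $\IP^1$ of any height and $p\ge5$, it holds at every non-closed point of an explicit dense open subset of the moduli space. For surfaces of degree $d\ge5$ in $\IP^3$ and $p\gg0$, it holds at every point of transcendence degree at least $(d+1)^2$ outside a proper closed subscheme of the parameter space. The Noether--Lefschetz components there have dimension $2d^2+1$. With the lifting theorem of Urbanik and Yang, it follows that the loci of this dimension carrying extra Tate classes are reductions of complex Noether--Lefschetz loci. The case of finite fields remains open.
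\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main Results}

Urbanik and Yang \cite{UY} proved that, in an arithmetic family with large monodromy and large period image, the line bundles on a sufficiently general fibre in characteristic $p$ all come from characteristic zero. Their motivation was the Tate conjecture. However, their theorem starts from a line bundle, whereas the Tate conjecture asks us to produce one from a cohomology class. This leaves a question: \textit{are the loci in characteristic $p$ along which extra Tate classes appear just the reductions of Noether--Lefschetz loci?} For a class of families including surfaces in $\IP^3$, we answer it for loci of the expected dimension and in a range of smaller dimensions.

Let $R\subseteq\IC$ be the ring of $N$-integers of a number field. Let $\sS$ be a smooth quasi-projective $R$-scheme with $\sS_\IC$ connected, and let $\sX\subseteq\IP^r_\sS$ be a smooth projective family of geometrically connected surfaces. We assume that the complex fibres span $\IP^r$ and have $b_1=0$ and $h:=h^{0,2}\ge2$. Let $g$ be the genus of a smooth hyperplane section; note that $g\ge2$.

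\begin{definition}\label{def:main}
The family has \emph{full monodromy} if the Zariski closure of the monodromy group of $\Hh^2_{\mathrm{prim}}(\sX_s,\IQ)$ contains the special orthogonal group.

Take a general $s\in\sS(\IC)$ and a general hyperplane section $\Gamma\subset\sX_s$. Consider the first-order deformations of the point $s$ and of the hyperplane along which the abstract curve $\Gamma$ does not move. Let $\rho$ be the rank of the Kodaira--Spencer map to $\Hom(\Hh^{1,1}(\sX_s),\Hh^{0,2}(\sX_s))$ on these deformations, and set
\[ c:=\min(\rho,\ h+g). \]
\end{definition}

If the period image has dimension $\rho_0$, then $\rho\ge\rho_0-(3g-3)$. By the \emph{codimension} of a point $z\in\sS$ we mean the codimension of its closure in the fibre of $\sS\to\Spec R$ containing it.

\begin{theorem}\label{thm:main}
Suppose that $\sX/\sS$ has full monodromy. There is a proper closed subscheme $\sE\subsetneq\sS$ such that the Tate conjecture holds for $\sX_z$ at every point $z\in\sS\smallsetminus\sE$ of positive residue characteristic and of codimension less than $c$.
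\end{theorem}

Noether--Lefschetz loci have expected codimension $h$. So when $c>h$ the theorem reaches the places where extra divisors occur, and it can be combined with \cite{UY}.

\begin{corollary}\label{cor:lift}
Suppose in addition that $c>h$. Then $\sE$ can be chosen so that, for $z$ as above, the Tate classes of $\sX_z$ are spanned by line bundles which lift to characteristic zero together with the surface. If $\sX_z$ has a nonzero primitive Tate class, then $z$ lies on the closure in $\sS$ of a complex Noether--Lefschetz component of codimension $h$.
\end{corollary}

Over finite fields we obtain a reformulation of the Tate conjecture that involves only the $\ell$-adic local system. Put $k=\overline{\IF}_p$ and let $s\in\sS(k)$. Say that a Tate class on $\sX_s$ \emph{spreads} if it is invariant under $\pi_1(Z,z_0)$ for some normal connected $k$-variety $Z$, quasi-finite over $\sS_k$ and of dimension at least $\dim\sS_k-h$, and some point $z_0$ over $s$.

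\begin{corollary}\label{cor:closed}
In the situation of Corollary~\ref{cor:lift}, let $s\in(\sS\smallsetminus\sE)(k)$. The Tate conjecture holds for $\sX_s$ if and only if its Tate classes are spanned by those which spread.
\end{corollary}

\subsection{Applications}

We treat the two main examples of \cite{UY}. Let $\sS_d$ be the $\IZ$-scheme of smooth surfaces of degree $d$ in $\IP^3$.

\begin{theorem}\label{thm:P3}
Let $d\ge5$. There is a dense open subscheme $U\subseteq\sS_d$ such that the Tate conjecture holds at every $z\in U$ whose residue field has characteristic $p>0$ and transcendence degree at least $(d+1)^2$ over $\IF_p$. The conclusions of Corollaries~\ref{cor:lift} and~\ref{cor:closed} hold on $U$, with $c=\binom{d+1}3$ and $h=\binom{d-1}3$.
\end{theorem}

The open set $U$ meets all but finitely many characteristics. Its Noether--Lefschetz components have dimension $2d^2+1$. Thus the theorem covers, for example, all of their subvarieties of a little more than half that dimension.

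For elliptic surfaces we need no lower bound on the characteristic, and one modulus is enough. Elliptic surfaces are taken to be relatively minimal and to have a section.

\begin{theorem}\label{thm:ell}
Let $X\to C$ be an elliptic surface over a finitely generated field $K$ of characteristic $p>0$. If the Tate conjecture fails for $X$, then $X_{\bar K}$ is birational to the pullback, along a nonconstant map $C_{\bar K}\to C_{0,\bar K}$, of an elliptic surface $X_0\to C_0$ over a finite field for which the Tate conjecture fails.
\end{theorem}

Let $p\ge5$. Call an elliptic surface over $\IP^1$ of height $n\ge1$ \emph{simply branched} if its $j$-map has the following properties over $\bar K$:
\begin{itemize}
\item it has degree $12n$ and simple poles;
\item all ramification indices are $3$ over $0$ and $2$ over $1728$;
\item every other fibre has at least $12n-1$ points.
\end{itemize}

\begin{corollary}\label{cor:ell}
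Let $p\ge5$ and $n\ge1$. A general elliptic surface of height $n$ in characteristic $p$ is simply branched. If a simply branched surface over a finitely generated field is not geometrically isomorphic, as an elliptic surface, to one defined over a finite field, then it satisfies the Tate conjecture.
\end{corollary}

Here $h^{0,2}=n-1$, and there is no condition on the Mordell--Weil rank. The proof also gives the rank part of the Birch--Swinnerton-Dyer conjecture, in Tate's form \cite{Tate65}, for the generic fibres of these surfaces.

\paragraph{Earlier work.} In positive characteristic the Tate conjecture is known for surfaces dominated by products of curves \cite{Tate66,Zarhin,Tate94}, for K3 surfaces (see \cite{MP} and its references), and for many other surfaces with $h^{0,2}=1$ \cite{HYZ,GY}. The last two cases go through the Kuga--Satake construction, which is unavailable when $h^{0,2}\ge2$. For elliptic surfaces over finite fields, Heegner points treat analytic rank at most one; see \cite{Ulmer} for a survey. The conjecture over finite fields would imply it over all finitely generated fields of characteristic $p$ \cite{Ambrosi}.

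We do not prove the conjecture for any new surface over a finite field. For surfaces in $\IP^3$ we also leave open the points of transcendence degree below $(d+1)^2$, and we do not make $U$ explicit.

\subsection{Methods}

As in Lefschetz's proof of the $(1,1)$-theorem, we replace a primitive class by its normal function. Suppose that a Tate class lives over a subvariety $Z$ of the moduli space. Let $B$ parametrize pairs consisting of a surface in $Z$ and a hyperplane section $\Gamma$. The normal function is then a class in $\Hh^1(B,V_\ell\,\mathrm{Jac}(\Gamma))$.

Instead of fixing the surface and moving the curve, we \emph{fix the curve and move the surface}. If $Z$ is large, the map from $B$ to the moduli space of curves has positive-dimensional fibres $F$. Over $F$ the family of curves is a product, so the isogeny theorem of Tate, Zarhin and Mori makes the normal function algebraic along $F$. Consequently, if the Tate conjecture fails, some nonzero class has a normal function that is trivial along every $F$. For elliptic surfaces the moduli space of the fibres is the $j$-line, and this step already gives Theorem~\ref{thm:ell}.

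In general we must exclude such a class. We pass to rigid cohomology and show that the class lifts to a flat section of $\Fil^1\Hh^2_{\mathrm{dR}}(X,\Gamma)$ along a jet of $F$ of order about $p$. Over $\IC$, the existence of such a lift is a condition of expected codimension $h+g$. In the range of Theorem~\ref{thm:main} the fibre $F$ is too large for this, so we have an unlikely intersection, and the Ax--Schanuel theorem confines it to a proper closed subscheme.

The principle that Ax--Schanuel controls jets in large characteristic is due to Urbanik \cite{Urbanik} and Urbanik--Yang \cite{UY}, building on \cite{BKU}. It is applied to a mixed variation in \cite{UY2}. We use it in the form of an ultraproduct argument. Proposition~\ref{prop:descent} is a relative form of Tate's argument for products of curves; for the general relation between analytic ranks and the Tate conjecture, see \cite{Tate65,EKQ}. We know of no reference for its application to the $j$-map, although that step is short and may be familiar to experts.

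\subsection{Notations and Conventions}

(i) We write $k=\overline{\IF}_p$, $W=W(k)$, and $\ell$ for any prime different from $p$. For $X$ smooth and projective over a finitely generated field $K$, a \emph{Tate class} is an element of $\Hh^2(X_{\bar K},\IQ_\ell(1))$ fixed by an open subgroup of the Galois group. The \emph{Tate conjecture} for $X$ says that these classes are spanned by divisors on $X_{\bar K}$.

(ii) Varieties over $k$, and the maps and coefficient objects on them, are tacitly given models over a finite field $\IF_q$, which we enlarge as needed. \'Etale cohomology is computed over $k$, and rigid cohomology on the model. If $M$ is a finite-dimensional space with an action of the geometric Frobenius $\Fr$, then $M^u$ is the largest subspace on which a power of $\Fr$ is unipotent. The functor $M\mapsto M^u$ is exact.

\section{Analytic Ranks}

\subsection{Counting Eigenvalues}

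Let $B$ be a smooth connected $k$-variety of dimension $D$. Let $\sF$ be a lisse $\IQ_\ell$-sheaf or an overconvergent $F$-isocrystal on $B$, pure of weight $w$, whose Frobenius characteristic polynomials have rational coefficients. The trace formula and Poincar\'e duality give
\begin{equation}\label{eq:trace}
\sum_{b\in B(\IF_{q^\nu})}\Tr(\Fr_b\mid\sF^\vee)=q^{\nu D}\sum_i(-1)^i\,\Tr(\Fr^{-\nu}\mid \Hh^i(B,\sF)).
\end{equation}
Moreover $\Hh^0(B,\sF)$ is pure of weight $w$, and $\Hh^i(B,\sF)$ has weights $\ge w+i$. These facts are in \cite{WeilII} for sheaves and in \cite{ELS,Ked1,Ked2} for isocrystals.

\begin{lemma}\label{lem:count}
Let $w=-i$ with $i\in\{0,1\}$. Then $\dim\Hh^i(B,\sF)^u$ is $(-1)^i$ times the sum, over all roots of unity $\zeta$, of the coefficients of $(\zeta q^D)^\nu$ in \eqref{eq:trace}. It depends only on the left side of \eqref{eq:trace} up to $O(q^{\nu(D-1/2)})$. In particular it is unchanged on shrinking $B$, and it is the same for a sheaf and an isocrystal with the same traces.
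\end{lemma}

\begin{proof}
Weight zero occurs only in $\Hh^i$. If an exponential sum $\sum c_\alpha\alpha^\nu$ is $O(\beta^\nu)$, then $c_\alpha=0$ whenever $|\alpha|>\beta$. Finally, removing a proper closed subset of $B$ changes the left side of \eqref{eq:trace} by $O(q^{\nu(D-1/2)})$.
\end{proof}

\begin{definition}
Let $L$ be a field finitely generated over $k$, and let $A/L$ be an abelian variety. Spread $A$ out to an abelian scheme over a smooth variety $B$ with function field $L$. The \emph{analytic rank} and the \emph{defect} of $A/L$ are
\[ \ran(A/L)=\dim\Hh^1(B,V_\ell A)^u,\qquad \delta(A/L)=\ran(A/L)-\rk A(L). \]
\end{definition}

The rank of $A(L)$ is finite by the Lang--N\'eron theorem, since $k$-points of abelian varieties are torsion. Both ranks are unchanged by finite purely inseparable extensions of $L$.

\subsection{Descent to the Field of Moduli}

We use the isogeny theorem of Tate, Zarhin and Mori \cite{Tate66,Zarhin}. It states that, for abelian varieties $A',A$ over a finitely generated field of characteristic $p$, the Galois-equivariant maps $V_\ell A'\to V_\ell A$ form the space $\Hom(A',A)\otimes\IQ_\ell$.

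\begin{proposition}\label{prop:descent}
Let $K_0\subseteq L$ be fields finitely generated over $k$, with $K_0$ algebraically closed in $L$. For every abelian variety $A/K_0$ we have $\delta(A/L)=\delta(A/K_0)$.
\end{proposition}

\begin{proof}
By induction we may assume that $L/K_0$ has transcendence degree one. After finite purely inseparable extensions of both fields, $L$ is the function field of a smooth projective geometrically connected curve $D/K_0$. Let $A'$ be its Jacobian, and spread $D$ out to a smooth projective family $\sD\to B_0$. The Leray spectral sequence gives
\[ 0\to\Hh^1(B_0,V_\ell A)\to\Hh^1(\sD,V_\ell A)\to\Hom_{\pi_1(B_0)}(V_\ell A',V_\ell A)\to0. \]
Exactness on the right holds because pullback on $\Hh^2$ is injective, as one sees by cupping with a relatively ample class and pushing forward.

Frobenius acts semisimply on the last term, because it does so on the Tate modules at a closed point of $B_0$. The $u$-part of that term therefore consists of the maps that are Galois-equivariant over $\IF_{q'}(B_0)$ for some $q'$. By the isogeny theorem it equals $\Hom_{K_0}(A',A)\otimes\IQ_\ell$. Thus
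\[ \ran(A/L)=\ran(A/K_0)+\rk\Hom_{K_0}(A',A). \]
On the other hand, $A(L)=\mathrm{Mor}_{K_0}(D,A)$ maps to $\Hom_{K_0}(A',A)$ with kernel $A(K_0)$ and finite cokernel. So the Mordell--Weil rank increases by the same amount.
\end{proof}

\section{Relative Noether--Lefschetz Loci}

\subsection{General Setup}\label{sec:setup}

Let $\sX/\sS$ be as in Theorem~\ref{thm:main}. We may assume $c\ge1$. Then $h^{1,1}_{\mathrm{prim}}\ge1$, so primitive cohomology has rank $b\ge5$. We are free to shrink $\sS$ and to increase $N$, so we arrange the following.
\begin{enumerate}
\item[(i)] The ring $R$ is unramified over $\IZ$, and the degree of the surfaces is invertible in $R$.
\item[(ii)] The Hodge cohomology sheaves of $\sX/\sS$ are locally free, and the Hodge--de Rham spectral sequence degenerates.
\item[(iii)] Every geometric fibre spans $\IP^r$, and its non-integral hyperplane sections have codimension at least two in the dual space $\check\IP^r$.
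\end{enumerate}
To justify (iii), consider a Lefschetz pencil on a complex fibre. Since $b_1=0$, the vanishing cycles span the first homology of a smooth member. They are conjugate up to sign, so all of them are nonzero. Hence every member of the pencil is integral, and (iii) follows by constructibility.

Let $\sB$ be the scheme of triples consisting of a point $s\in\sS$, a hyperplane cutting out a smooth curve $\Gamma\subset\sX_s$, and a basis of $\Hh^0(\Gamma,\omega_\Gamma^{\otimes3})$. It is smooth over $\sS$ with geometrically irreducible fibres. The universal curve $\sC\to\sB$ is pulled back along a morphism
\[ \pi:\sB\to\sM, \]
where $\sM$ is the Hilbert scheme of smooth tricanonically embedded curves of genus $g$, which is smooth and quasi-projective over $R$. Let $e$ be the dimension of a general nonempty fibre of $\pi_\IC$. The period map of the surfaces has generic rank $\rho$ on such a fibre, so $e\ge c$.

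Let $\sH$ be the first de Rham cohomology of $\sC/\sB$, and let $\sP$ be the primitive second de Rham cohomology of $\sX/\sS$. Let $\sW$ be the second de Rham cohomology of the pair $(\sX_\sB,\sC)$, computed by the complex $\ker(\Omega^\bullet_{\sX_\sB/\sB}\to\Omega^\bullet_{\sC/\sB})$. By (i) and (ii) we have an exact sequence of filtered flat bundles on $\sB$,
\begin{equation}\label{eq:ext}
0\to\sH\to\sW\to\sP\to0,
\end{equation}
which remains exact on $\Fil^1$. The subbundle $\Fil^1$ has corank $g$ in $\sH$ and corank $h$ in $\sP$.

\subsection{The Complex Case}

Over $\IC$, the bundle $\sW$ underlies an admissible variation of mixed Hodge structures $\IW$ with fibres $\Hh^2(\sX_s,\Gamma)$. Write $H$ and $P$ for the fibres of its two graded pieces. Let $\mathbf U=\Hom(P,H)$, viewed as the group of automorphisms of a fibre of $\IW$ acting trivially on $H$ and on $P$.

\begin{lemma}\label{lem:mon}
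The connected algebraic monodromy group of $\IW$ on $\sB_\IC$ contains $\mathbf U$ and surjects onto $\SO(P)$.
\end{lemma}

\begin{proof}
The second assertion is the hypothesis of full monodromy. For the first, fix the surface $X=\sX_s$, and let $G_s$ be the algebraic monodromy group obtained by moving the hyperplane. It acts trivially on $P$, and on $H$ through the full group $\Sp(H)$ \cite[5.10]{WeilI}. The intersection $G_s\cap\mathbf U$ is an $\Sp(H)$-submodule of $\Hom(P,H)$. It therefore equals $\Hom(P/P',H)$ for some subspace $P'\subseteq P$.

On the preimage of $P'$ in $\Hh^2(X,\Gamma)$, the group $G_s$ acts through the reductive group $\Sp(H)$. So every element of $P'$ lifts to an invariant of $\Hh^2(X,\Gamma)$. It suffices to show that there are no nonzero invariants.

Take a Lefschetz pencil through $\Gamma$, with thimbles $\Delta_i$ and vanishing cycles $\delta_i\neq0$. The thimbles generate $\Hh_2(X,\Gamma)$, and the local monodromies act on this group by
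\[ \gamma\mapsto\gamma\pm\langle\partial\gamma,\delta_i\rangle\Delta_i; \]
see \cite{Lamotke} or \cite[Ch.~2--3]{Voisin}. The boundary map $\partial$ is onto $\Hh_1(\Gamma,\IQ)$. An invariant class therefore vanishes on every $\Delta_i$, and so is zero.
\end{proof}

We need two general theorems. Let $\IW$ be an admissible graded-polarizable variation of integral mixed Hodge structures on a smooth connected variety $Q$, and let $G$ be the Zariski closure of its monodromy group.
\begin{itemize}
\item \textit{Normality} \cite[Lem.~4, Thm~1]{Andre}. At a Hodge generic point, $G^\circ$ is a normal subgroup of the Mumford--Tate group.
\item \textit{Ax--Schanuel} \cite[Thm~1.1]{BT}, see also \cite{BCFN}. The Zariski closure of a flat leaf in the frame bundle is a $G$-torsor $\Omega\to Q$. If $A$ is an irreducible analytic germ which is Zariski dense in $Q$, then the Zariski closure of its lift to the leaf has dimension at least $\dim A+\dim G$.
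\end{itemize}

\begin{proposition}\label{prop:complex}
Let $x\in\sB(\IC)$ be very general, and let $\Phi$ be the germ at $x$ of the fibre of $\pi$. Let $w$ be a flat section of $\sW$ near $x$ whose image $v$ in $\sP$ is nonzero. Then the germ $\{y\in\Phi: w(y)\in\Fil^1\}$ has dimension at most $e-c$.
\end{proposition}

\begin{proof}
We may assume that $x$ is Hodge generic for $\IW$, that $\Phi$ is smooth of dimension $e$, and that the period map of $\sP$ has constant rank $\rho$ on $\Phi$. Suppose that $A$ is an irreducible component of the germ with $\dim A>e-c$. Since $c\le\rho$, the period map is nonconstant on $A$.

Let $Q$ be the smooth locus of the Zariski closure of $A$, so that $\dim Q\le e$. Let $G$ be the algebraic monodromy group of $\IW|_Q$. The curve is constant on $Q$, so $G\subseteq\mathbf U\rtimes\mathrm O(P)$. We claim that
\[ G^\circ=\mathbf U\rtimes\SO(P). \]

The closure of $Q$ contains $x$, so a very general point of $Q$ is Hodge generic in $\sB_\IC$. By normality, $G^\circ$ is normalized by the connected monodromy group of $\sB_\IC$. By Lemma~\ref{lem:mon}, the image of $G^\circ$ in the almost simple group $\SO(P)$ is then normal. This image is nontrivial, since a polarized variation with finite monodromy has constant period map. So it is all of $\SO(P)$. Lemma~\ref{lem:mon} also shows that $G^\circ$ contains the commutators $[G^\circ,\mathbf U]$. These are the maps $u\circ(\gamma-1)$ with $u\in\Hom(P,H)$ and $\gamma\in\SO(P)$, and they span $\mathbf U$. This proves the claim.

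Since $v\ne0$, the orbit $Gw$ consists of all vectors whose image in $P$ is nonzero and has the same square as $v$. It has dimension $(b-1)+2g$. At every point of $Q$, the quadratic form is nonzero on $\Fil^1P$, because $h^{1,1}_{\mathrm{prim}}\ge1$. So the orbit meets $\Fil^1$ in dimension at most $(b-h-1)+g$.

It follows that the frames which carry $w$ into $\Fil^1$ form a subvariety of $\Omega$ of dimension at most $\dim Q+\dim G-(h+g)$. This subvariety contains the lift of $A\cap Q$ to the leaf. By Ax--Schanuel,
\[ \dim A\le\dim Q-(h+g)\le e-c, \]
a contradiction.
\end{proof}

\subsection{Construction of the Exceptional Locus}

Put $a=e-c+1\ge1$ and $t=(t_1,\dots,t_a)$.

\begin{definition}\label{def:jet}
An \emph{excess jet} at a point $x\in\sB(\overline{\IF}_p)$ is a pair $(\iota,w)$ with the following properties.
\begin{enumerate}
\item[(i)] The morphism $\iota:\Spec\overline{\IF}_p[\![t]\!]\to\sB_{\overline{\IF}_p}$ is centred at $x$ and injective on tangent spaces, and $\pi\circ\iota$ is constant.
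\item[(ii)] The section $w$ of $\iota^*\Fil^1\sW$ satisfies $\nabla w\equiv0 \pmod{(t)^{p-1}}$.
\item[(iii)] The image of $w(0)$ in $\sP_x$ is nonzero.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:E}
There is a proper closed subscheme $\sE'\subsetneq\sB$ containing every point, in every positive characteristic, at which there is an excess jet.
\end{proposition}

\begin{proof}
Suppose not. The integral scheme $\sB$ has countably many proper closed subsets; enumerate them. Choose an excess jet $(\iota_n,w_n)$ at a point outside the first $n$ of them. The characteristics $p_n$ tend to infinity. We may assume that all these points lie in one affine open set which maps to an affine open set of $\sM$ and on which $\sW$, $\Fil^1\sW$ and $\sP$ are free. The jets are then tuples of power series.

Take the ultraproduct of their coefficients along a nonprincipal ultrafilter. We obtain a pair $(\iota,w)$ defined over a countable field $k_\infty$ of characteristic zero. It satisfies (i) and (iii), the section $w$ lies in $\Fil^1$, and $\nabla w=0$. The centre of $\iota$ lies over the generic point of $\sB$.

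Choose a very general $x\in\sB(\IC)$ over the generic point of $\sB$. It defines an embedding of the function field of $\sB$ into $\IC$, which extends to $k_\infty$. Thus we may regard $\iota$ as a formal closed immersion into the fibre of $\pi$ through $x$. The section $w$ is the restriction along $\iota$ of the analytic flat section with initial value $w(0)$. So the germ in Proposition~\ref{prop:complex} has dimension at least $a=e-c+1$, a contradiction.
\end{proof}

We define $\sE\subsetneq\sS$ to be the complement of the image of $\sB\smallsetminus\sE'$, together with the part of $\sS$ removed in \S\ref{sec:setup}. It is closed because $\sB\to\sS$ is smooth.

\section{Proofs of Theorems}

\subsection{From Surfaces to Jacobians}\label{sec:jac}

Fix a map $R\to k$ and an unramified morphism $Z\to\sS_k$ from a smooth connected variety of dimension $n$. Put $K=k(Z)$. Let $B$ be a dense open subset of $\sB\times_\sS Z$. Put $L=k(B)$, and let $J/L$ be the Jacobian of the generic curve. Let $P_\ell$ be the primitive part of the local system on $Z$ with fibres $\Hh^2(\sX_z,\IQ_\ell(1))$.

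\begin{lemma}\label{lem:an}
We have $\ran(J/L)=\dim\Hh^0(Z,P_\ell)^u$.
\end{lemma}

\begin{proof}
We count points over $\IF_q$, letting $q$ run through the powers of its initial value. For $z\in Z(\IF_q)$, put $a_z=\Tr(\Fr_z\mid P_\ell)$. Then $\#\sX_z=1+q+qa_z+q^2$. Counting incident pairs of a point and a hyperplane gives
\[ \sum_{\Lambda\in\check\IP^r(\IF_q)}\bigl(\#(\sX_z\cap\Lambda)-1-q\bigr)=\#\sX_z\cdot\#\IP^{r-1}-(1+q)\,\#\IP^r=q^ra_z+O(q^{r-1}). \]
A summand is $O(q^{1/2})$ if the section is geometrically integral, and is $O(q)$ in any case. By \S\ref{sec:setup}(iii), the singular sections contribute $O(q^{r-1/2})$. A smooth section $\Gamma$ contributes $-\Tr(\Fr\mid\Hh^1(\Gamma))$.

Now sum over $z$ and over the bases of $\Hh^0(\Gamma,\omega^{\otimes3}_\Gamma)$, and discard the complement of $B$. With $D=\dim B$, we get
\[ -\sum_{x\in B(\IF_q)}\Tr(\Fr_x\mid\Hh^1(\sC_x))=q^{D-n}\sum_{z\in Z(\IF_q)}a_z+O(q^{D-1/2}). \]
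Since $\Hh^1(\sC_x)$ is dual to $V_\ell J$ and $P_\ell$ is self-dual, Lemma~\ref{lem:count} gives the result.
\end{proof}

\begin{lemma}\label{lem:MW}
We have $\rk J(L)\le\rk\Pic(\sX_K)-1$.
\end{lemma}

\begin{proof}
The field $L$ is purely transcendental over $L_0=K(\check\IP^r)$, so $J(L)=J(L_0)$. The incidence variety in $\sX_K\times\check\IP^r$ is a projective bundle over $\sX_K$. Its Picard group is generated by $\Pic(\sX_K)$ and $\sO_{\check\IP^r}(1)$, and it surjects onto the Picard group of the generic hyperplane section $\Gamma/L_0$. Hence $\Pic(\sX_K)\to\Pic(\Gamma)$ is surjective. The hyperplane class has nonzero degree on $\Gamma$, and $J(L_0)/\Pic^0(\Gamma)$ is torsion. The bound follows.
\end{proof}

\subsection{The $p$-adic Realization}\label{sec:padic}

By the comparison between crystalline and de Rham cohomology, \eqref{eq:ext} is an exact sequence of $F$-crystals on $\sB_k$. Write $\varphi$ for its Frobenius. Modulo $p$, the map $\varphi$ kills $\Fil^1$ in all three terms. For $\sH$ and $\sP$ over a reduced base, its kernel modulo $p$ is exactly $\Fil^1$ \cite[8.26]{BO}.

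The sequence is also overconvergent. Indeed, consider a smooth projective morphism of smooth quasi-projective $W(\IF_q)$-schemes. Its Gauss--Manin connection computes the relative rigid cohomology of the special fibre. This is an overconvergent $F$-isocrystal whose underlying convergent $F$-isocrystal is relative crystalline cohomology; see \cite[Thm~5]{Berthelot}, \cite[\S4]{Tsuzuki}, and the survey \cite{Lazda}. This applies to $\sH$ and $\sP$. The complexes computing relative rigid cohomology are functorial in the special fibre. So the Taylor maps and Frobenius also act on the cone of restriction from $\sX_\sB$ to $\sC$, and they are isomorphisms by the five lemma.

After a Tate twist, which replaces $\varphi$ by $\varphi/p$, we therefore have an exact sequence of overconvergent $F$-isocrystals
\begin{equation}\label{eq:dagger}
0\to\sH^\dagger\to\sW^\dagger\to\sP^\dagger\to0.
\end{equation}
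Here $\sH^\dagger$ is pulled back from $\sM$ and has the same traces as $V_\ell J$. Likewise $\sP^\dagger$ is pulled back from $\sS$ and has the same traces as $P_\ell$.

\begin{lemma}\label{lem:inj}
Let $B\to B_0$ be a dominant morphism of smooth connected $k$-varieties, and let $\sF$ be an overconvergent $F$-isocrystal on $B_0$. After shrinking $B_0$ and replacing $B$ by the preimage, the map $\Hh^1(B_0,\sF)\to\Hh^1(B,\sF)$ is injective.
\end{lemma}

\begin{proof}
Choose a closed point of the generic fibre. Its residue field is purely inseparable over a finite separable extension of $k(B_0)$. After shrinking, we thus find a finite \'etale cover $B_1\to B_0$ whose composite with a power of the Frobenius of $B_1$ factors through $B$. Pullback along a finite \'etale cover is injective, by the trace map. Frobenius acts bijectively on the cohomology of an $F$-isocrystal.
\end{proof}

The next lemma removes the denominators from a horizontal lift. Let $\iota:\Spec k[\![t]\!]\to\sB_k$ be a morphism with $\pi\circ\iota$ constant. Evaluate the crystals on $A=W[\![t]\!]$, with the Frobenius lift $t_i\mapsto t_i^p$.

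\begin{lemma}\label{lem:integral}
Let $\xi\in\sP_A$ be horizontal with $\varphi\xi=p\xi$. Suppose that $\xi$ lifts to a horizontal element of $\sW_A[1/p]$. Then $\xi\bmod p$ lifts to an element $w\in\Fil^1(\sW_A/p)$ with $\nabla w\equiv0\pmod{(t)^{p-1}}$.
\end{lemma}

\begin{proof}
The curve is constant along $\iota$. Hence $\sH_A=M\otimes_WA$, where $M$ is its first crystalline cohomology. Put $V=p\varphi^{-1}$ on $M$. Then $\Fil^1(\sH_A/p)=(VM/pM)\otimes k[\![t]\!]$.

Since $\varphi\xi\equiv0\pmod p$, the reduction of $\xi$ lies in $\Fil^1$. Choose a lift $u\in\sW_A$ of $\xi$ whose reduction lies in $\Fil^1$. Then $\varphi u\in p\sW_A$, so $(\varphi/p-1)u\in M\otimes A$. Write the horizontal lift as $u+y$, where
\[ y=\sum_\alpha y_\alpha t^\alpha\in M\otimes A[1/p]. \]
Subtracting a constant, we may assume $y_0=0$.

The element $(\varphi/p-1)(u+y)$ is horizontal and lies in $M\otimes A[1/p]$, so it is constant. Therefore all nonconstant coefficients of $(\varphi/p-1)y$ lie in $M$. Explicitly,
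\[ y_\alpha\in M\ \text{ if } p\nmid\alpha,\qquad V^{-1}y_\alpha-y_{p\alpha}\in M\ \text{ for all }\alpha. \]
Iterating the second relation gives $y_\alpha-V^my_{p^m\alpha}\in VM$ for every $m$.

Decompose $M=M'\oplus M''$, with $V$ bijective on $M'$ and topologically nilpotent on $M''$. Let $p\nmid\alpha$. The $M'$-component of $y_\alpha$ lies in $M'=VM'$. The coefficients of $y$ have bounded denominators, so the $M''$-component of $V^my_{p^m\alpha}$ tends to zero as $m\to\infty$. Hence $y_\alpha\in VM$.

This applies to all $\alpha$ with $0<|\alpha|<p$. So $u+\sum_{|\alpha|<p}y_\alpha t^\alpha$ is integral, and its reduction $w$ lies in $\Fil^1$. It differs from a horizontal element by terms of degree at least $p$, which gives the congruence for $\nabla w$.
\end{proof}

\subsection{Proofs of Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z\notin\sE$ be a point of characteristic $p$ and of codimension at most $c-1$. Suppose that $\sX_z$ has a Tate class which is not algebraic. We may take this class to be primitive. We shall construct an excess jet outside $\sE'$.

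\medskip\noindent\textbf{Step 1: The defect is positive.}
The class is defined over a finite separable extension of the residue field of $z$. So it gives an element of $\Hh^0(Z,P_\ell)^u$ for a smooth connected $k$-variety $Z$ which is \'etale over an open subset of a component of $\overline{\{z\}}_k$. We use the notation of \S\ref{sec:jac}. Since $z\notin\sE$, we may choose $B$ to avoid $\sE'$.

The primitive divisor classes on $\sX_K$ span a subspace of $\Hh^0(Z,P_\ell)^u$ of dimension $\rk\Pic(\sX_K)-1$, and our class lies outside it. Lemmas~\ref{lem:an} and~\ref{lem:MW} give $\delta(J/L)>0$.

\medskip\noindent\textbf{Step 2: Descent.}
Let $K_0$ be the algebraic closure in $L$ of the function field of the image of $B\to\sM_k$. Then $J$ is defined over $K_0$. By Proposition~\ref{prop:descent}, $\delta(J/K_0)>0$, and in particular $\ran(J/K_0)>0$.

After shrinking, $B\to\sM_k$ factors through a dominant map $\pi_0:B\to B_0$, where $B_0$ is smooth with function field $K_0$. We may assume that $B_0$ satisfies the conclusion of Lemma~\ref{lem:inj} for $\sH^\dagger$. By Lemma~\ref{lem:count}, the subspace
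\[ \mathcal N=\pi_0^*\,\Hh^1(B_0,\sH^\dagger)^u\subseteq\Hh^1(B,\sH^\dagger)^u \]
is nonzero.

\medskip\noindent\textbf{Step 3: A class whose normal function comes from $B_0$.}
Pullback to $B$, followed by the connecting map of \eqref{eq:dagger}, gives a Frobenius-equivariant map
\[ \partial:\Hh^0(Z,\sP^\dagger)^u\to\Hh^1(B,\sH^\dagger)^u. \]
By Lemmas~\ref{lem:count} and~\ref{lem:an}, its source and target have the same dimension. Therefore $\partial^{-1}(\mathcal N)\ne0$.

This subspace is stable under $\varphi/p$ and has slope zero. After extending scalars to $W[1/p]$, the Dieudonn\'e--Manin theorem provides a nonzero element $\xi$ in it with $\varphi\xi=p\xi$. We may take $Z$ affine, and view $\xi$ as a horizontal section of $\sP[1/p]$ on a formal lift of $Z$. Multiply $\xi$ by a power of $p$ so that it is integral and not divisible by $p$. Let $B'\subseteq B$ be the dense open subset over which its reduction does not vanish.

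\medskip\noindent\textbf{Step 4: The excess jet.}
The closure of $\pi(\sB)$ in $\sM$ is flat over $R$, so its fibres have dimension at most $\dim\sB_k-e$. Thus $\dim B_0\le\dim\sB_k-e$. Also $\dim B\ge\dim\sB_k-(c-1)$. Hence every component of every nonempty fibre of $B'\to B_0$ has dimension at least $e-c+1=a$.

Let $F$ be a smooth affine open subset of such a fibre, taken with its reduced structure. Since $\partial\xi$ is pulled back from $B_0$, it restricts to zero on $F$. So $\xi$ lifts to a horizontal section of $\sW^\dagger|_F$. On a formal lift of $F$, this is a horizontal section of $\sW[1/p]$.

Choose a point of $F$ and a smooth formal subscheme $\operatorname{Spf}k[\![t_1,\dots,t_a]\!]$ of $F$ centred there. Let $\iota$ be the resulting map to $\sB_k$. It is injective on tangent spaces because $Z\to\sS_k$ is unramified, and $\pi\circ\iota$ is constant. Lemma~\ref{lem:integral} now provides a section $w$ satisfying Definition~\ref{def:jet}(ii). Condition (iii) holds because $F\subseteq B'$. Thus $(\iota,w)$ is an excess jet outside $\sE'$, contradicting Proposition~\ref{prop:E}.
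\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
The family has large monodromy in the sense of \cite{UY}, its very general fibre has Picard number one, and its Kodaira--Spencer map has generic rank at least $\rho>h$. The main theorems of \cite[\S1.1]{UY} therefore apply. They state that, outside a proper closed subscheme, every line bundle on a geometric fibre lifts to characteristic zero, and every component of the locus of Picard number greater than one is flat over $R$ of codimension $h$. Add this subscheme to $\sE$ and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
A Tate class which spreads over $Z$ gives a Tate class on the generic fibre over $Z$. The generic point of $Z$ maps outside $\sE$, to a point of codimension at most $h<c$. By Theorem~\ref{thm:main} the class is algebraic there, and so by specialization it is algebraic on $\sX_s$.

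Conversely, the deformation space of a line bundle on $\sX_s$ is cut out by at most $h$ equations \cite[\S2.2]{UY}. The relative Picard scheme is unramified over $\sS_k$, since $h^{0,1}=0$. So it has a component of dimension at least $\dim\sS_k-h$ through the given line bundle. The class spreads over the normalization of this component.
\end{proof}

\section{Applications and Examples}

\subsection{Elliptic Surfaces}

\begin{proposition}\label{prop:j}
Let $E$ be an elliptic curve over a field $L$ finitely generated over $k$, with $j(E)\notin k$. Let $K_0$ be the algebraic closure of $k(j(E))$ in $L$. Then either $\delta(E/L)=0$, or $E$ is the base change of an elliptic curve $E_0/K_0$ with $\delta(E_0/K_0)=\delta(E/L)$.
\end{proposition}

\begin{proof}
Choose $E_1/K_0$ with the same $j$-invariant as $E$. If $E\cong E_{1,L}$, apply Proposition~\ref{prop:descent}. Otherwise $E$ is the twist of $E_{1,L}$ by a separable quadratic extension $L'/L$. Both ranks decompose into eigenspaces under the involution $\sigma$ of $L'/L$, so
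\[ \delta(E_1/L')=\delta(E_1/L)+\delta(E/L). \]
Let $K_0'$ be the algebraic closure of $K_0$ in $L'$. The fixed field of $\sigma$ on $K_0'$ is $K_0$.

If $K_0'=K_0$, Proposition~\ref{prop:descent} gives $\delta(E_1/L')=\delta(E_1/K_0)=\delta(E_1/L)$, and hence $\delta(E/L)=0$. Otherwise $K_0'/K_0$ is a separable quadratic extension and $L'=LK_0'$. Then $E$ is the base change of the corresponding twist $E_0$ of $E_1$, and Proposition~\ref{prop:descent} applies to $E_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
If the $j$-map is constant on $C$, then $X_{\bar K}$ is dominated by a product of curves, and the Tate conjecture holds by the isogeny theorem \cite[\S5]{Tate94}. So assume that it is nonconstant. Let $E$ be the generic fibre, let $i:C^\circ\hookrightarrow C$ be the locus of good reduction, and put $V=V_\ell E$.

There is a Galois-equivariant decomposition
\[ \Hh^2(X_{\bar K},\IQ_\ell(1))=\mathrm{Triv}\oplus\Hh^1(C_{\bar K},i_*V), \]
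where $\mathrm{Triv}$ is spanned by the zero section and the fibre components. By the Shioda--Tate formula, the divisor classes in the second summand span a copy of $E(\bar K(C))\otimes\IQ_\ell$.

Suppose that the second summand contains a non-algebraic Tate class. Extend $K$ so that the class is defined over it, and then replace $K$ by its compositum with $k$. Write $K=k(Z)$ and $L=K(C)$, and spread $C^\circ$ out to a smooth variety $B\to Z$. Since the $j$-map is nonconstant, $\Hh^0(C^\circ_{\bar K},V)=0$. After shrinking $Z$, the Leray spectral sequence therefore gives
\[ \Hh^1(B,V)=\Hh^1(C^\circ_{\bar K},V)^{\pi_1(Z)}. \]
As $\Hh^1(C_{\bar K},i_*V)$ injects into $\Hh^1(C^\circ_{\bar K},V)$, the space $\Hh^1(B,V)^u$ contains both $E(L)\otimes\IQ_\ell$ and our class. Thus $\delta(E/L)>0$.

By Proposition~\ref{prop:j}, $E$ is the base change of some $E_0/K_0$ with $\delta(E_0/K_0)>0$. Here $K_0=k(C_0)$ for a smooth projective curve $C_0$. The inclusion $K_0\subseteq K(C)$ defines a map $C\to C_{0,K}$, which is nonconstant because the $j$-map factors through it.

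Let $X_0\to C_0$ be the elliptic surface of $E_0$. Over a sufficiently large finite field, $\ran(E_0/K_0)$ is the order of vanishing of $L(E_0,s)$ at $s=1$. By \cite{TateBourbaki}, the Tate conjecture for $X_0$ would force this order to equal the Mordell--Weil rank. So the Tate conjecture fails for $X_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ell}]
Write the surface as $y^2=x^3+a_4x+a_6$, with $a_4$ and $a_6$ of degrees $4n$ and $6n$. Generically they are squarefree and coprime. This gives the required degree of $j$ and the required indices over $0$ and $1728$.

Away from the zeros of $a_4a_6$, the function $j$ is a fixed M\"obius transform of $a_4^3/a_6^2$. Fix $a_6$. The $2$-jet of $a_4$ at one point, or its $1$-jets at two points, can be prescribed freely. Since $p\ne3$, the same is true of $a_4^3/a_6^2$. Now count conditions.
\begin{itemize}
\item A multiple pole imposes two conditions, with one free point.
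\item A point of ramification index at least $3$ imposes two conditions, with one free point.
\item Two ramification points in one fibre impose three conditions, with two free points.
\end{itemize}
So none of these occurs generically, and a general surface is simply branched.

Now let $X$ be simply branched and not defined over a finite field. Suppose that $X_{\bar K}$ is birational to the pullback of a surface $X_0\to C_0$ defined over $k$, along a map $\phi$ of degree $m$. By Theorem~\ref{thm:ell}, it suffices to show that $X_0$ is rational. By hypothesis $m\ge2$. Write $j=j_0\circ\phi$.

If $j_0$ were ramified over a value other than $0$ and $1728$, the fibre of $j$ over that value would have at most $12n-m\le12n-2$ points. So $j_0$ is branched only over $0$ and $1728$, with indices dividing $3$ and $2$ respectively. A tame connected cover of $\IP^1$ branched over at most two points is totally ramified over both. Hence $j_0$ is an isomorphism, and we may take $\phi=j$.

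Since $\deg j=12n$ is the Euler number of $X$, the singular fibres of $X$ are all of type $\mathrm I_1$ and lie over the poles of $j$. The map $\phi$ is \'etale at some point over every value other than $0$ and $1728$. Therefore $X_0$ has a fibre of type $\mathrm I_1$ at $\infty$, fibres with potentially good reduction at $0$ and $1728$, and no other singular fibres. Its Euler number is at most $1+10+10<24$, so $X_0$ is rational.
\end{proof}

Since $\delta(E_0/K_0)=0$ for a rational elliptic surface, Proposition~\ref{prop:j} also gives $\delta(E/L)=0$ for the surfaces in Corollary~\ref{cor:ell}. This is the rank statement mentioned in the introduction.

\subsection{Surfaces in $\IP^3$}

\begin{proof}[Proof of Theorem~\ref{thm:P3}]
The universal family over $\sS_d$ has full monodromy \cite{Beauville}. Embed it by $\sO(2)$, so that the hyperplane sections are the intersections with quadrics. Then
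\[ h=\binom{d-1}3,\qquad g=(d-1)^2,\qquad h+g=\binom{d+1}3. \]

Let $S_m$ be the space of complex forms of degree $m$ in four variables. For a smooth $F\in S_d$, let $J_d\subseteq S_d$ be the degree $d$ part of its Jacobian ideal. For $d\ge5$, Griffiths' infinitesimal Torelli theorem says that $J_d$ is the kernel of the Kodaira--Spencer map on $S_d$ \cite[Ch.~6]{Voisin}. The deformations $F+\varepsilon QG$, with $G\in S_{d-2}$, preserve the curve $F=Q=0$.

We claim that $QS_{d-2}\cap J_d=0$ for general $F$ and $Q$. This is an open condition, so it suffices to give one example. Take $F=\sum x_i^d$ and $Q=x_0x_1-x_2x_3$. Then $J_d$ is spanned by the sixteen monomials $x_ix_j^{d-1}$. Under the Segre parametrization of the quadric, these become pairwise distinct monomials. So they are linearly independent modulo $Q$, which proves the claim.

It follows that $\rho\ge\dim S_{d-2}=\binom{d+1}3$, and hence $c=\binom{d+1}3>h$. The scheme $\sS_d$ has relative dimension $\binom{d+3}3-1$, and $\binom{d+3}3-\binom{d+1}3=(d+1)^2$. So a point has codimension less than $c$ exactly when its residue field has transcendence degree at least $(d+1)^2$. Now apply Theorem~\ref{thm:main} and its corollaries.
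\end{proof}

\subsection{The Role of the Exceptions}

The Tate conjecture passes from a surface to any surface that it dominates. So the exception in Theorem~\ref{thm:ell} cannot be removed without proving the conjecture for elliptic surfaces over finite fields.

The same is true of the exceptional locus in Theorem~\ref{thm:P3}. Let $F=0$ be a smooth surface over $\IF_q$ of degree $d_0\ge5$ prime to $p$, and let $G=(G_0,\dots,G_3)$ be generic forms of degree $m$. Then $F(G)=0$ is a smooth surface of degree $d=d_0m$ which dominates $F=0$. The forms $(\partial_iF)(G)$ are a regular sequence of degree greater than $m$, so $G\mapsto F(G)$ has injective differential. These surfaces therefore move in a family of dimension $4\binom{m+3}3-1$, which exceeds $(d+1)^2$ for large $m$. A version of Theorem~\ref{thm:P3} with $U=\sS_d$ for all $d$ would thus imply the Tate conjecture for $F=0$.

\end{document}
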